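\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newcommand{\BIS}{\#{\rm BIS}}
\newcommand{\SAT}{\#{\sc Sat}}
\newcommand{\AP}{\leq_{\mathrm{AP}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fail}{{\sc Fail}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\zero}{\mathbf{0}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{An Instance Checker and a Universal Algorithm for \BIS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Approximately counting the independent sets of a bipartite graph (\BIS) is conjectured to have no FPRAS and yet not to be NP-hard. We prove that \BIS\ has an instance checker: with the help of an untrusted program for the same problem, a polynomial-time verifier can certify an estimate from above as well as from below. The checker works for all positive log-supermodular weights, including those of the ferromagnetic random-cluster model. We deduce that one explicit algorithm, correct on all bipartite graphs, runs in expected polynomial time on every hereditary class that has an FPRAS. We also deduce that \BIS\ is not NP-hard unless {\sc Sat} has an instance checker and, unconditionally, that black-box reductions from {\sc Sat} to log-supermodular counting need exponential size. Whether \BIS\ has an FPRAS remains open.
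\end{abstract}

\section{Introduction}

Most natural counting problems either have a fully polynomial randomized approximation scheme (FPRAS) or are as hard to approximate as \SAT. Dyer, Goldberg, Greenhill and Jerrum~\cite{DGGJ04} found a family that resists this classification. Its representative is \BIS, the problem of counting the independent sets of a bipartite graph. The standing conjecture has two halves: \BIS\ has no FPRAS, and there is no approximation-preserving reduction (AP-reduction) from \SAT\ to \BIS.

Much depends on this conjecture. Cai et al.~\cite{CGG16} showed that antiferromagnetic 2-spin systems on bounded-degree bipartite graphs are \BIS-equivalent throughout the tree non-uniqueness region, apart from the Ising model with no field. The ferromagnetic Ising model with mixed fields is also \BIS-equivalent~\cite{GJ07}, and the ferromagnetic Potts model is \BIS-hard~\cite{GJ12}.

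The best known algorithm is due to Liu and Yin~\cite{LY26}. It takes time $\exp(O(n^{1/3}\log^{4/3}n))$ on $n$-vertex graphs. Narang~\cite{Nar26} has given separations between bipartite and general graphs. Both halves of the conjecture remain open. In particular, the algorithm of~\cite{LY26} does not exclude NP-hardness, since an AP-reduction may enlarge an instance by any polynomial.

For other candidates for intermediate complexity, such as graph isomorphism, an important piece of evidence is structural. These problems have \emph{instance checkers}~\cite{BK95}: a program that claims to solve the problem can be audited efficiently on any given input, using only calls to that program. No NP-complete problem is known to have a checker. For approximate counting the difficulty is one-sided. A lower bound on a partition function is certified by exhibiting enough weight. An upper bound asserts that no weight has been overlooked anywhere, for example in a phase that a Markov chain has never visited. The sum-check protocol~\cite{LFKN92} certifies upper bounds, but its prover must solve \#P-hard problems exactly.

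We show that for \BIS\ approximate answers suffice. The natural setting is that of a weight $w\colon\{0,1\}^n\to\mathbb{Q}_{>0}$ which is \emph{log-supermodular}, meaning that
\[
w(x\wedge y)\,w(x\vee y)\geq w(x)\,w(y)\qquad\text{for all }x,y\in\{0,1\}^n.
\]
Its partition function is $Z=\sum_x w(x)$. For a prefix $\omega\in\{0,1\}^k$, let $Z(\omega)$ be the total weight of the configurations that begin with $\omega$. We are given a procedure for evaluating $w$, and an integer $W\geq1$ such that changing one coordinate changes $\ln w$ by at most $W$. We call these data an \emph{instance}. Our main technical theorem is as follows.

\begin{theorem}\label{thm:main}
There is a randomized verifier which takes an instance and $\eps,\delta\in(0,1)$, asks a prover for estimates of values $Z(\omega)$ to accuracy $\eps/(64n^2)$, and outputs a number or \fail. It runs in time polynomial in $n$, $W$, $1/\eps$, $\ln(1/\delta)$ and the time needed to evaluate $w$, and has the following properties.
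\begin{enumerate}
\item For every prover, the probability that it outputs a number outside $[e^{-\eps}Z,e^{\eps}Z]$ is at most $\delta$.
\item If the prover is a randomized approximation scheme for the values $Z(\omega)$, then the probability that it outputs \fail\ is at most $\delta$.
\end{enumerate}
\end{theorem}

The proof supplies a counterpart to Gibbs' variational inequality. Suppose the prover claims a conditional probability for each variable given the earlier ones, and let $q(x)$ be the product of these claims along $x$. Gibbs' inequality says that $\E\ln(w(x)/q(x))\leq\ln Z$ when $x$ is drawn from $q$. In place of a single configuration we grow a random maximal chain $c_0<c_1<\dots<c_n$ of the cube, inserting one variable at a time. Write $d_j=\ln(w(c_j)/q(c_j))$ and $t_+=\max\{t,0\}$. We find an insertion rule under which
\begin{equation}\label{eq:reverse}
\ln Z\leq\E\Big[d_0+\sum_{j=1}^n(d_j-d_{j-1})_+\Big]
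\end{equation}
for all claims that are monotone along the chains. Both inequalities are equalities when the claims are true. Thus the exponentially many configurations that the verifier never sees are controlled by $n+1$ random ones.

For the hard-core model on a bipartite graph, fixing a prefix leaves an induced subgraph. This gives our main result.

\begin{theorem}\label{thm:BIS}
\BIS\ has an instance checker. So does the hard-core model on bipartite graphs at any fixed rational activity $\lambda>0$, and the checker queries only induced subgraphs of its input. The random-cluster model on multigraphs, with fixed rational cluster weight $q\geq1$ and edge weight $v>0$, has a checker that queries only minors of its input.
\end{theorem}

\begin{corollary}\label{cor:equiv}
Every problem that is AP-equivalent to \BIS\ has an instance checker.
\end{corollary}

This covers the \BIS-equivalent 2-spin systems of~\cite{CGG16}. The program being checked may be any heuristic, such as a Markov chain with no proven mixing time. By contrast, diagnosing the convergence of a general Markov chain is computationally hard~\cite{BBM11}.

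The checker bears on both halves of the conjecture. It turns the first half into a question about a single algorithm. Call a class of graphs \emph{hereditary} if it is closed under taking induced subgraphs.

\begin{theorem}\label{thm:universal}
There is an explicit randomized approximation scheme $\mathcal{A}$ for \BIS, correct on all bipartite graphs, with the following property. Let $\mathcal{C}$ be a hereditary class, and let $M$ be a randomized approximation scheme for \BIS\ on $\mathcal{C}$ that takes time at most $T(N,\eps)$ on graphs with at most $N$ vertices and accuracies $\eps'\geq\eps$. Then the expected running time of $\mathcal{A}$ on an $N$-vertex graph in $\mathcal{C}$ is at most
\[
C_M\cdot T\big(N,\eps/(64N^2)\big)^3\cdot\poly(N,1/\eps),
\]
where $C_M$ depends only on $M$. In particular, \BIS\ has an FPRAS on $\mathcal{C}$ if and only if $\mathcal{A}$ runs in expected polynomial time on $\mathcal{C}$.
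\end{theorem}

The algorithm is not told the class, and membership in the class need not be decidable. For the second half of the conjecture we obtain the following barrier.

\begin{corollary}\label{cor:sat}
If \SAT\ is AP-reducible to \BIS, then {\sc Sat} has an instance checker.
\end{corollary}

Whether {\sc Sat} has a checker has been open since~\cite{BK95}, and relative to an oracle it does not~\cite{FRS94}. Mahmoody and Xiao~\cite{MX10} use the same barrier for other reductions. In the black-box setting the conclusion is unconditional. There the reduction may use any log-supermodular weight, and each value of that weight may itself depend on queries to the formula (Definition~\ref{def:bb}).

\begin{theorem}\label{thm:bb}
Every black-box reduction from satisfiability on $m$ variables to approximate log-supermodular counting has cost at least $(2^m/21)^{1/6}$.
\end{theorem}

Simulating the counting oracle by the algorithm of~\cite{LY26} gives only a polynomial lower bound on this cost.

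These results do not settle the conjecture. We do not improve the worst-case running time of~\cite{LY26}. Our protocol uses polynomially many rounds, so Corollary~\ref{cor:sat} does not yield a collapse of the polynomial hierarchy.

The closest earlier work is the concave variational formula of Liu and Yin~\cite{LY26}, which combines the sequential perturbation identity of Hazan and Jaakkola~\cite{HJ12} with the Lov\'asz extension. It produces lower bounds on $\ln Z$, and~\eqref{eq:reverse} can be regarded as a dual to it. Upper bounds for log-supermodular models were obtained by Djolonga and Krause~\cite{DK14} and by Shpakova and Bach~\cite{SB16}, but they are not tight in general. Our use of chains comes from Edmonds' greedy algorithm~\cite{Edm70}. Passing a claim from one variable to the next is the pattern of sum-check~\cite{LFKN92}, and passing an affine bound through the stages of a convex program is familiar from stochastic dual dynamic programming~\cite{PP91}. Theorem~\ref{thm:universal} follows from the checker by Levin's universal search~\cite{Lev73}, as in Barak's work~\cite{Bar02}.

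Section~\ref{sec:prelim} defines reductions and checkers. Section~\ref{sec:tests} describes two tests and states their properties. Section~\ref{sec:protocol} derives Theorems~\ref{thm:main} and~\ref{thm:BIS} and Corollary~\ref{cor:equiv} from these properties, which are proved in Section~\ref{sec:insertion}. Sections~\ref{sec:universal} and~\ref{sec:hardness} contain the remaining applications.

\section{Approximation-Preserving Reductions and Checkers}\label{sec:prelim}

Let $g$ be a non-negative function. A \emph{randomized approximation scheme} for $g$ takes an input $I$ and an accuracy $\eps\in(0,1)$ and returns a rational number which, with probability at least $3/4$, lies in $[e^{-\eps}g(I),e^{\eps}g(I)]$. We call a number in this interval \emph{correct}. The scheme is an FPRAS if its running time is polynomial in $|I|$ and $1/\eps$. Taking the median of $O(\ln(1/\delta))$ runs lowers the error probability to $\delta$. We assume that answers are rounded to polynomially many bits.

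An \emph{AP-reduction} from $g$ to $h$ is a randomized algorithm with an oracle for $h$. Its running time, and the inverse accuracies in its calls, are polynomial in $|I|$ and $1/\eps$. It must be a randomized approximation scheme for $g$ whenever the oracle is one for $h$~\cite{DGGJ04}. We then write $g\AP h$.\\

\noindent{\bf Name.} \BIS.\\
\noindent{\bf Instance.} A bipartite graph $G$.\\
\noindent{\bf Output.} The number of independent sets of $G$.\\

More generally, the hard-core partition function $Z_G(\lambda)$ is the sum of $\lambda^{|S|}$ over the independent sets $S$ of $G$. The random-cluster partition function of a multigraph $(V,E)$ is $\sum_{A\subseteq E}q^{\kappa(A)}v^{|A|}$, where $\kappa(A)$ is the number of components of $(V,A)$. For integer $q$ it is the partition function of the ferromagnetic Potts model.

A \emph{program} is a possibly randomized map from queries to answers. Each call to it takes one step.

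\begin{definition}\label{def:checker}
An {\bf instance checker} for $g$ is a randomized algorithm which has access to a program $P$, takes an input $(I,\eps,\delta)$, and outputs a number or \fail\ in time polynomial in $|I|$, $1/\eps$ and $\ln(1/\delta)$. For every $P$, it outputs an incorrect number with probability at most $\delta$. If $P$ is a randomized approximation scheme for $g$, it outputs \fail\ with probability at most $\delta$.
\end{definition}

For a decision problem, a checker outputs an answer or \fail\ under the same two conditions. Comparing that answer with the program's own gives the formulation of Blum and Kannan~\cite{BK95}.

For an instance $w$ we use the notation
\[
f=\ln w,\qquad F(\omega)=\ln Z(\omega),\qquad R(\omega)=F(\omega1)-F(\omega0),\qquad \phi(t)=\ln(1+e^t).
\]
Thus $R(\omega)\in[-W,W]$ is the true log-odds of the next variable. The function $\phi$ is convex, $0<\phi'<1$, and $\phi(t)-\phi(-t)=t$. Since $Z(\omega)=Z(\omega0)+Z(\omega1)$,
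\begin{equation}\label{eq:step}
F(\omega0)=F(\omega)-\phi(R(\omega)),\qquad F(\omega1)=F(\omega)-\phi(-R(\omega)).
\end{equation}

We need one outside inequality, the four functions theorem~\cite{AD78}. It states that if non-negative functions on $\{0,1\}^n$ satisfy $g_1(x)g_2(y)\leq g_3(x\wedge y)g_4(x\vee y)$ for all $x,y$, then $(\sum g_1)(\sum g_2)\leq(\sum g_3)(\sum g_4)$. Given prefixes $\omega\leq\omega'$ of the same length, take $g_1,\dots,g_4$ to be $w$ restricted to the configurations beginning with $\omega1$, $\omega'0$, $\omega0$ and $\omega'1$, respectively. The conclusion is that
\begin{equation}\label{eq:mono}
R(\omega)\leq R(\omega')\qquad\text{whenever }\omega\leq\omega'.
\end{equation}

\section{Key Properties of the Two Tests}\label{sec:tests}

Each test has rounds $k=0,\dots,n-1$. In each round the prover makes claims about log-odds, and the verifier then makes a random choice. The prover may use the whole history and its own randomness. In this section arithmetic is exact.

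\begin{definition}\label{def:lower}
The {\bf lower test} keeps a prefix $\omega$, initially empty, and a label $a$, initially $0$. In each round the prover sends $\rho\in[-W,W]$. With probability $e^{-\phi(\rho)}$ the verifier replaces $(\omega,a)$ by $(\omega0,\,a-\phi(\rho))$. With the remaining probability $e^{-\phi(-\rho)}$ it replaces $(\omega,a)$ by $(\omega1,\,a-\phi(-\rho))$. After the last round it outputs $L=f(\omega)-a$.
\end{definition}

A \emph{labelled chain of level $k$} consists of points $\zero=c_0<c_1<\dots<c_k=\mathbf{1}$ of $\{0,1\}^k$ and real labels $a_0,\dots,a_k$. Consecutive points differ in exactly one coordinate. The label $a_j$ is the claimed log-probability of the prefix $c_j$.

\begin{definition}\label{def:upper}
The {\bf upper test} keeps a labelled chain. Initially this is the empty prefix with label $0$. In round $k$ the prover sends numbers
\[
-W\leq\rho_0\leq\rho_1\leq\dots\leq\rho_k\leq W,
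\]
one for each point of the chain. The verifier sets $s_0=0$, $s_{k+1}=1$ and
\begin{equation}\label{eq:slopes}
s_j=\int_0^1\phi'\big((1-u)\rho_{j-1}+u\rho_j\big)\,du\qquad(1\leq j\leq k).
\end{equation}
It chooses $r\in\{0,\dots,k\}$ with probability $p_r=s_{r+1}-s_r$ and passes to the chain
\[
c_00<\dots<c_r0<c_r1<\dots<c_k1.
\]
The point $c_j0$ receives the label $a_j-\phi(\rho_j)$, and the point $c_j1$ receives the label $a_j-\phi(-\rho_j)$. After the last round the verifier puts $d_j=f(c_j)-a_j$ and outputs
\[
U=d_0+\sum_{j=1}^n(d_j-d_{j-1})_+.
\]
\end{definition}

We have $\phi'(\rho_{j-1})\leq s_j\leq\phi'(\rho_j)$ for $1\leq j\leq k$, so the $p_r$ form a probability distribution. Neither test looks at $w$ until its final step.

The first lemma says that no prover can move either output in the wrong direction on average.

\begin{lemma}\label{lem:sound}
For every instance and every prover, $\E L\leq\ln Z\leq\E U$.
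\end{lemma}

The second says that accurate claims make both outputs accurate on every run. Call a prover \emph{$\eta$-accurate} on a run if each number that it sends for a prefix $\omega$ is within $\eta$ of $R(\omega)$.

\begin{lemma}\label{lem:complete}
If the prover is $\eta$-accurate on a run, then every label $a$ attached to a prefix $\omega$ in that run satisfies $|a-(F(\omega)-\ln Z)|\leq n\eta$. Consequently $L\geq\ln Z-n\eta$ in the lower test, and $U\leq\ln Z+3n^2\eta$ in the upper test.
\end{lemma}

By~\eqref{eq:mono}, the exact prover, which sends $R(\omega)$ for each $\omega$, is admissible in both tests. The two lemmas therefore give
\[
\max_{\text{provers}}\E L=\ln Z=\min_{\text{provers}}\E U.
\]

\section{The General Protocol}\label{sec:protocol}

\subsection{Proof of Theorem~\ref{thm:main}}

Divide $w$ by $w(\zero)$, so that $f(\zero)=0$, and restore this factor at the end. Then $|f|\leq nW$. Every label lies in $[-2nW,0]$, because $0\leq\phi(\pm\rho)\leq2W$. Hence $L$ and every $d_j$ lie in $[-nW,3nW]$. With $B=7n^2W$ we have $|L|,|U|\leq B$. Put
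\[
\eta=\frac{\eps}{16n^2},\qquad m=\left\lceil128B^2\eps^{-2}\ln(4/\delta)\right\rceil.
\]

The verifier runs each test $m$ times, one run after another. When a test needs a number for a prefix $\omega$, the verifier asks for estimates of $Z(\omega1)$ and $Z(\omega0)$ to accuracy $\eta/4$. Each estimate is a median of $O(\ln(mn/\delta))$ answers, and malformed or non-positive answers are replaced by $1$. The verifier rounds the logarithm of the ratio to a rational number within $\eta/2$, and clips it to $[-W,W]$. Call the result $\tilde\rho(\omega)$. It uses $\rho=\tilde\rho(\omega)$ in the lower test and
\[
\rho_j=\max_{i\leq j}\tilde\rho(c_i)
\]
in the upper test. These messages are admissible whatever the answers are.

Let $\bar L$ and $\bar U$ be the average outputs. The verifier computes each to within $\eps/16$. If the computed value of $\bar U-\bar L$ exceeds $\eps/2$, it outputs \fail. Otherwise it outputs a rational number whose logarithm is within $\eps/8$ of the computed value of $\bar L$.

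The messages are rationals of polynomial length, so the probabilities in the tests can be computed to any required number of bits in polynomial time. With $O(\ln(mn/\delta))$ bits, the verifier's random choices can be coupled to agree with the exact ones except with probability $\delta/2$ in total. It remains to bound each failure probability by $\delta/2$ when the choices are exact.

For the first property, apply Lemma~\ref{lem:sound} to each run, conditioned on the earlier runs. The conditional mean of $U$ is at least $\ln Z$ and that of $L$ is at most $\ln Z$. By the Azuma--Hoeffding inequality, each of the events
\[
\bar U<\ln Z-\eps/8\qquad\text{and}\qquad\bar L>\ln Z+\eps/8
\]
has probability at most $\exp(-m(\eps/8)^2/(2B^2))\leq\delta/4$. Suppose that neither occurs and that a number is output. Then $\bar U-\bar L\leq5\eps/8$, so
\[
\ln Z-3\eps/4\leq\bar L\leq\ln Z+\eps/8.
\]
The logarithm of the output is within $3\eps/4+\eps/16+\eps/8<\eps$ of $\ln Z$.

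For the second property, there are $O(mn^2)$ medians, and all of them are correct except with probability $\delta/2$. In that case $|\tilde\rho(\omega)-R(\omega)|\leq\eta$ for every prefix queried. Taking running maxima preserves this accuracy, since~\eqref{eq:mono} gives
\[
R(c_j)-\eta\leq\rho_j\leq\max_{i\leq j}R(c_i)+\eta=R(c_j)+\eta.
\]
Lemma~\ref{lem:complete} now shows that $\bar U-\bar L\leq4n^2\eta=\eps/4$. The computed difference is at most $3\eps/8$, and the verifier does not fail.\qed

\subsection{Completing the Proof of Theorem~\ref{thm:BIS}}

Let $G$ be bipartite with parts $V_1=\{v_1,\dots,v_n\}$ and $V_2$. We may assume that $n\geq1$. Identify $x\in\{0,1\}^n$ with a subset of $V_1$, and write $N(x)$ for its neighbourhood. Summing over the vertices of $V_2$ gives $Z_G(\lambda)=\sum_xw(x)$, where
\[
w(x)=\lambda^{|x|}(1+\lambda)^{|V_2\setminus N(x)|}.
\]
The function $|N(x)|$ is submodular, so $w$ is log-supermodular. Any positive integer $W\geq|\ln\lambda|+|V_2|\ln(1+\lambda)$ is admissible. For $\omega\in\{0,1\}^k$ we have
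\[
Z(\omega)=\lambda^{|\omega|}Z_{G_\omega}(\lambda),
\]
where $G_\omega$ is induced by $\{v_{k+1},\dots,v_n\}\cup(V_2\setminus N(\omega))$. A program for the hard-core model can thus act as the prover in Theorem~\ref{thm:main}. The second property needs it to be a randomized approximation scheme only on the induced subgraphs of $G$. Taking $\lambda=1$ gives \BIS.

For the random-cluster model, use one variable per edge and put $w(A)=q^{\kappa(A)}v^{|A|}$. The rank function $|V|-\kappa(A)$ of the cycle matroid is submodular, so $w$ is log-supermodular for $q\geq1$. Any positive integer $W\geq\ln q+|\ln v|$ is admissible. Here $Z(\omega)$ is $v^{|\omega|}$ times the partition function of the minor in which the edges set to $1$ are contracted and those set to $0$ are deleted. Theorem~\ref{thm:main} applies again.\qed

\subsection{Transferring the Checker}

\begin{lemma}\label{lem:transfer}
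If $g\AP\BIS$, then there is an algorithm that satisfies Definition~\ref{def:checker} for $g$, except that its guarantee against \fail\ assumes $P$ to be a randomized approximation scheme for \BIS.
\end{lemma}

\begin{proof}
Run the AP-reduction $O(\ln(1/\delta))$ times and take the median. Let $K$ be a polynomial bound on the total number of oracle calls. Answer each call using the checker for \BIS\ with error parameter $\delta/(2K)$, and output \fail\ if any of these checks fails. The guarantee against \fail\ follows from a union bound.

For arbitrary $P$, consider an idealized oracle which runs the same check, but substitutes the true value whenever the check fails or returns an incorrect number. This oracle is always correct. With it, the median is incorrect with probability at most $\delta/2$. Couple the real and idealized executions. They agree until a check fails, in which case the real output is \fail, or until a check returns an incorrect number. The latter event has probability at most $\delta/2$.
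\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Let $P$ be a program for $g$. Composing it with the reduction $\BIS\AP g$, stopped at its polynomial time bound, gives a program for \BIS. This is a randomized approximation scheme whenever $P$ is one. Use it in Lemma~\ref{lem:transfer}.
\end{proof}

\section{Inserting a Variable into a Chain}\label{sec:insertion}

In this section we prove Lemmas~\ref{lem:sound} and~\ref{lem:complete}.

The $k+1$ points of a labelled chain of level $k$ are affinely independent. There is therefore a unique affine function $\ell$ on $\mathbb{R}^k$ with $\ell(c_j)=a_j$ for all $j$. Explicitly, if $c_j$ and $c_{j-1}$ differ in coordinate $i_j$, then
\[
\ell(x)=a_0+\sum_{j=1}^k(a_j-a_{j-1})\,x_{i_j}.
\]
Define the \emph{height} of the labelled chain to be
\[
D=\max_{\omega\in\{0,1\}^k}\big(F(\omega)-\ell(\omega)\big).
\]
The maximum is over all prefixes, including those off the chain. The verifier cannot compute it. However, the initial height is $\ln Z$, and we shall see that the height never decreases in expectation and that the final height is at most $U$.

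\begin{lemma}\label{lem:insert}
Fix a labelled chain of level $k<n$ with height $D$, and an admissible message $\rho_0,\dots,\rho_k$. Let $D_r$ be the height of the chain obtained when the verifier chooses $r$. Then $D\leq\sum_rp_rD_r$.
\end{lemma}

\begin{proof}
Consider the piecewise linear function
\[
\psi(t)=\phi(\rho_0)+\sum_{r=0}^kp_r\,(t-\rho_r)_+.
\]
It has slope $0$ to the left of $\rho_0$ and slope $1$ to the right of $\rho_k$. If $\rho_{j-1}<\rho_j$, then its slope between these points is $p_0+\dots+p_{j-1}=s_j$, which by~\eqref{eq:slopes} is the slope of the chord of $\phi$. Since $\phi$ is convex and $0<\phi'<1$, it follows that
\begin{equation}\label{eq:psi}
\psi(\rho_j)=\phi(\rho_j)\ \text{ for all }j,\qquad\psi(t)\geq\phi(t)\ \text{ for all }t\in\mathbb{R}.
\end{equation}

Let $\ell_r$ be the affine function of the chain obtained from the choice $r$. That chain contains both $c_r0$ and $c_r1$, and their labels differ by $\phi(\rho_r)-\phi(-\rho_r)=\rho_r$. Hence
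\begin{equation}\label{eq:last}
\ell_r(\omega1)=\ell_r(\omega0)+\rho_r\qquad\text{for all }\omega\in\{0,1\}^k.
\end{equation}
For $j\leq r$, the point $c_j0$ is on the new chain and $\ell_r(c_j0)=a_j-\phi(\rho_j)$. For $j\geq r$, the point $c_j1$ is on the new chain, so~\eqref{eq:last} gives
\[
\ell_r(c_j0)=a_j-\phi(-\rho_j)-\rho_r=a_j-\phi(\rho_j)+\rho_j-\rho_r.
\]
The message is non-decreasing, so in both cases
\[
\ell_r(c_j0)=a_j-\phi(\rho_j)+(\rho_j-\rho_r)_+.
\]
Averaging over $r$ and using~\eqref{eq:psi}, we obtain
\[
\phi(\rho_0)+\sum_rp_r\,\ell_r(c_j0)=a_j-\phi(\rho_j)+\psi(\rho_j)=a_j.
\]
An affine function is determined by its values on the chain. Therefore
\begin{equation}\label{eq:average}
\phi(\rho_0)+\sum_rp_r\,\ell_r(\omega0)=\ell(\omega)\qquad\text{for all }\omega\in\{0,1\}^k.
\end{equation}

Now take any $\omega\in\{0,1\}^k$. By the definition of $D_r$ and by~\eqref{eq:last}, both $F(\omega0)$ and $F(\omega1)-\rho_r$ are at most $\ell_r(\omega0)+D_r$. Using~\eqref{eq:step}, \eqref{eq:psi} and~\eqref{eq:average},
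\begin{align*}
F(\omega)&=F(\omega0)+\phi(R(\omega))\\
&\leq F(\omega0)+\psi(R(\omega))\\
&=\phi(\rho_0)+\sum_rp_r\max\{F(\omega0),\,F(\omega1)-\rho_r\}\\
&\leq\phi(\rho_0)+\sum_rp_r\big(\ell_r(\omega0)+D_r\big)\\
&=\ell(\omega)+\sum_rp_rD_r.
\end{align*}
Maximizing over $\omega$ proves the lemma.
\end{proof}

Log-supermodularity played no part in Lemma~\ref{lem:insert}. It enters at the last level, through the argument behind Edmonds' greedy algorithm~\cite{Edm70}.

\begin{lemma}\label{lem:final}
A labelled chain of level $n$ has height at most $d_0+\sum_{j=1}^n(d_j-d_{j-1})_+$, where $d_j=f(c_j)-a_j$.
\end{lemma}

\begin{proof}
For $x\in\{0,1\}^n$ we have $F(x)=f(x)$, and
\[
f(x)=f(c_0)+\sum_{j=1}^n\big(f(x\wedge c_j)-f(x\wedge c_{j-1})\big).
\]
The $j$th term vanishes if $x_{i_j}=0$. If $x_{i_j}=1$, then the points $x\wedge c_j$ and $c_{j-1}$ have meet $x\wedge c_{j-1}$ and join $c_j$. In that case the term is at most $f(c_j)-f(c_{j-1})$, by supermodularity of $f$. Subtracting $\ell(x)$ gives
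\[
f(x)-\ell(x)\leq d_0+\sum_{j=1}^n(d_j-d_{j-1})\,x_{i_j}\leq d_0+\sum_{j=1}^n(d_j-d_{j-1})_+.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
In the upper test, condition on the history up to and including the prover's message in round $k$. Lemma~\ref{lem:insert} shows that the expected height after this round is at least the height before it. The initial height is $\ln Z$, and the final height is at most $U$ by Lemma~\ref{lem:final}. Hence $\E U\geq\ln Z$.

In the lower test, consider $F(\omega)-a$. It starts at $\ln Z$ and ends at $L$. Let $\pi_b$ be the probability of appending the bit $b$ in a given round. Appending $b$ adds $\ln\pi_b$ to the label. By concavity of the logarithm, the expected value after the round is
\[
\sum_{b\in\{0,1\}}\pi_b\ln\frac{Z(\omega b)}{\pi_b}-a\leq F(\omega)-a.
\]
Hence $\E L\leq\ln Z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
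The empty prefix has label $0$, which is its value of $F-\ln Z$. Compare the rule for updating labels with~\eqref{eq:step}. Since $\phi$ is $1$-Lipschitz, each round adds at most $\eta$ to the error in a label. This proves the first assertion. It follows that $L$ and all the $d_j$ are within $n\eta$ of $\ln Z$. In particular, $U\leq\ln Z+n\eta+n\cdot2n\eta\leq\ln Z+3n^2\eta$.
\end{proof}

\section{The Universal Algorithm}\label{sec:universal}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Fix a standard enumeration $M_1,M_2,\dots$ of randomized Turing machines. On input $(G,\eps)$, the algorithm $\mathcal{A}$ works in stages $s=1,2,\dots$. In stage $s$, for each $i\leq s$, it runs the checker of Theorem~\ref{thm:BIS} on $(G,\eps,8^{-s})$. The program being checked is $M_i$, limited to $2^s$ steps per call and given the answer $1$ if it runs out of time. The algorithm halts as soon as some check outputs a number, and returns that number.

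On every bipartite graph, the probability of returning an incorrect number is at most
\[
\sum_{s\geq1}s\,8^{-s}=\frac{8}{49}<\frac14.
\]
Stage $s$ takes time $4^s\poly(s,N,1/\eps)$, allowing quadratic overhead for simulation.

Suppose that $G\in\mathcal{C}$ and $M=M_i$. Write $T=T(N,\eps/(64N^2))$ and $s_0=\max\{i,\lceil\log_2T\rceil\}$. The checker queries only induced subgraphs of $G$, and these belong to $\mathcal{C}$. For $s\geq s_0$ the time limit does not affect $M$ on these queries. So stage $s$, if reached, fails to halt with probability at most $8^{-s}$. The expected running time is at most
\[
\sum_{s\leq s_0}4^s\poly(s,N,1/\eps)+\sum_{s>s_0}8^{-(s-1)}4^s\poly(s,N,1/\eps)\leq C_M\,T^3\poly(N,1/\eps).
\]
Taking $M$ to be exhaustive counting shows that $\mathcal{A}$ halts with probability $1$ on every bipartite graph.

Finally, if $\mathcal{A}$ has polynomial expected running time on $\mathcal{C}$, stop it after $20$ times that bound. The result is an FPRAS on $\mathcal{C}$, since $8/49+1/20<1/4$. The converse is the bound just proved.
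\end{proof}

As always with universal search, the constant $C_M$ is far too large for practical use.

\section{Reductions from Satisfiability}\label{sec:hardness}

\subsection{AP-Reductions}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
Every function in \#P has an FPRAS that uses an oracle for {\sc Sat}~\cite{Sto83}. A program $P$ for {\sc Sat} therefore yields a program for \BIS, which is a randomized approximation scheme whenever $P$ is correct. If $P$ is randomized, we first amplify it by majority vote.

Suppose that \SAT\ is AP-reducible to \BIS. Apply Lemma~\ref{lem:transfer} to the input formula with this program and with $\eps=1/2$. A correct estimate of the number of satisfying assignments is zero if and only if the formula is unsatisfiable. Answering accordingly, and passing on any \fail, gives an instance checker for {\sc Sat}.
\end{proof}

\subsection{Black-Box Reductions}

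A black-box reduction sees a formula on $m$ variables only through its truth table $z\in\{0,1\}^N$, where $N=2^m$.

\begin{definition}\label{def:bb}
A {\bf black-box reduction of cost $T$} is a randomized algorithm that reads at most $T$ bits of $z$ and makes at most $T$ oracle calls, adaptively. A call specifies $n$, $W$ and $\eps\in(0,1)$ with $n,W,1/\eps\leq T$. It also specifies a deterministic procedure that computes each value $w^z(x)$ by reading at most $T$ bits of $z$. For the given $z$, the weight $w^z$ must be log-supermodular with bound $W$. The oracle returns a number within a factor $e^{\eps}$ of its partition function. For every $z$ and every such oracle, the algorithm must decide whether $z\neq\zero$ with probability at least $2/3$.
\end{definition}

An instance in such a call can depend on all $N$ bits of $z$. Without the requirement of log-supermodularity, a single call with $n=m$ would suffice. The next lemma explains why the requirement matters: a change in the partition function is visible on a small random set of configurations.

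\begin{lemma}\label{lem:certificate}
For every instance $w$ there is a random set $Q\subseteq\{0,1\}^n$ of size at most $n+2$ with the following property. Let $w'$ be any instance with the same $n$ and $W$, and with partition function $Z'$. If $|\ln Z'-\ln Z|>\eps$, where $\eps\in(0,1)$, then $w'$ differs from $w$ somewhere on $Q$ with probability at least $\eps/(2nW)$.
\end{lemma}

\begin{proof}
Run both tests with the exact prover for $w$. Let $Q$ consist of the final point $x$ of the lower test and the final chain $c_0,\dots,c_n$ of the upper test. Its distribution depends only on $w$. Since $\zero\in Q$, we may assume that $w'(\zero)=w(\zero)$. Put $h=\ln w'-\ln w$. Then $h(\zero)=0$, and changing one coordinate changes $h$ by at most $2W$.

By Lemma~\ref{lem:complete} with $\eta=0$, the label of each final point $y$ is $\ln w(y)-\ln Z$. The same prover is admissible for $w'$. Applying Lemma~\ref{lem:sound} to $w'$ gives
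\[
\E\,h(x)\leq\ln Z'-\ln Z\leq\E\sum_{j=1}^n\big(h(c_j)-h(c_{j-1})\big)_+.
\]
Both random variables have absolute value at most $2nW$, and both vanish when $h$ is zero on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bb}]
Let $e_i$ be the $i$th unit vector. Consider a call that is legal for $z=\zero$. Say that $i$ is \emph{sensitive} for this call if the call is also legal for $z=e_i$, and the logarithms of the two partition functions differ by more than $\eps$.

Draw $Q$ as in Lemma~\ref{lem:certificate} for $w^{\zero}$, and evaluate $w^{\zero}$ on $Q$. This reads at most $(n+2)T$ bits of $z$. The weights $w^{\zero}$ and $w^{e_i}$ can differ on $Q$ only if bit $i$ is among those read. So each sensitive bit is read with probability at least $\eps/(2nW)$, and the number of sensitive bits is at most
\[
(n+2)T\cdot\frac{2nW}{\eps}\leq6T^5.
\]

Choose the oracles as follows. For $z=\zero$, return exact values. For $z=e_i$, return the partition function of $w^{\zero}$ whenever that is a permitted answer, and the exact value otherwise. Fix the coins of the reduction. On input $\zero$, at most $T+6T^6\leq7T^6$ bits are read directly or are sensitive for some call. For every other $i$, induction on the steps shows that the execution on $e_i$ is identical to the execution on $\zero$.

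For each $i$, however, the two executions must differ with probability at least $1/3$ over the coins. Summing over $i$ gives $N/3\leq7T^6$, that is, $T\geq(2^m/21)^{1/6}$.
\end{proof}

\end{document}
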